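# Uniqueness of bounded solutions and global well-posedness for the non-cutoff Boltzmann equation in bounded domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that bounded, rapidly decaying, vacuum-free weak solutions of the Boltzmann equation without angular cutoff are unique. The data may be large and merely measurable. The spatial domain is the torus or any bounded $C^2$ domain, with inflow, diffuse or Maxwell boundary conditions. The same theorem holds for the Landau–Coulomb equation. We also construct global Boltzmann solutions for all small weighted $L^\infty$ perturbations of a Maxwellian, under diffuse or Maxwell reflection. For these boundary laws, this solves the Boltzmann case of the $L^\infty_{x,v}$ problem raised by Duan, Liu, Sakamoto and Strain.

## 1. Introduction

### 1.1. Setting and results

Let $Y=\partial_t+v\cdot\nabla_x$. We study $YF=Q(F,F)$ for $x\in\Omega$, $v\in\mathbb R^3$, where
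$$\langle Q(f,g),\psi\rangle=\int f_*\,g\,(\psi'-\psi)\,d\beta,\qquad d\beta=B\,d\sigma\,dv_*\,dv,\qquad B=|v-v_*|^\gamma b(\cos\theta).$$
Here $f_*=f(v_*)$, $\psi'=\psi(v')$ and $v'=\frac12(v+v_*+|v-v_*|\sigma)$. After the usual symmetrization, $b\asymp\theta^{-2-2s}$ on $(0,\pi/2]$ and $b=0$ elsewhere. We assume
$$0<s<1,\qquad \gamma>-3,\qquad -\tfrac32<\kappa:=\gamma+2s\le2 .$$
This includes every inverse power law, for which $\gamma=1-4s$.

The domain $\Omega$ is $\mathbb T^3$ or a bounded connected $C^2$ domain with outer normal $n$. Let $\Sigma_\pm$ be the parts of $\Sigma=(0,T)\times\partial\Omega\times\mathbb R^3$ where $\pm v\cdot n>0$, and let $R_xv=v-2(v\cdot n)n$. On $\Sigma_-$ we impose
$$F=\mathcal RF+F_b,\qquad \mathcal RF=(1-\iota(x))F(t,x,R_xv)+D(x,v)\int F(t,x,u)(u\cdot n)_+\,du. \tag{1.1}$$
We assume that $\iota$ is Lipschitz with $0<\iota_0\le\iota\le1$, that $D\ge0$ with $D+|\nabla D|\lesssim\langle v\rangle^{-q}$, and that $F_b\ge0$ is uniformly Hölder continuous. This covers inflow and non-isothermal walls.

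The *Maxwell law* is the case $F_b=0$, $D=\sqrt{2\pi}\,\iota\mu$, where $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. Diffuse reflection is the Maxwell law with $\iota=1$.

**Definition.** A *bounded solution* on $[0,T]$ is a distributional solution $F\in L^2((0,T)\times\Omega;H^s_{\rm loc})$ whose trace (Lemma 2.2) satisfies (1.1), and such that for some $A$
$$0\le F\le A\langle v\rangle^{-q},\qquad \int F\,dv\ge A^{-1}\quad\text{a.e.}$$

Throughout, $q\ge q_0$, where $q_0$ depends only on $B$.

**Theorem 1 (uniqueness for large, rough data).** Two bounded solutions with the same initial datum coincide. Moreover, let $F_n,F$ be bounded solutions with a common $A$, and let $F_n(0)\to F(0)$ in distributions. Then $F_n\to F$ locally uniformly in $(0,T]\times\Omega\times\mathbb R^3$.

**Theorem 2 (global well-posedness).** Impose the Maxwell law in a bounded connected $C^2$ domain. For every $\eta>0$ there is $\epsilon>0$ such that every measurable $F_0\ge0$ with $|F_0-\mu|\le\epsilon\langle v\rangle^{-q}$ generates a unique global bounded solution. It satisfies $|F-\mu|\le\eta\langle v\rangle^{-q}$. As $t\to\infty$, it converges in $L^1$ to the multiple of $\mu$ with the same mass.

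**Theorem 3.** Theorem 1 also holds for the Landau equation with $-3\le\gamma\le0$, with $s=1$ in the definition.

No regularity or compatibility is required of $F_0$, and $\Omega$ need not be convex. We do not treat pure specular reflection or rates of convergence.

### 1.2. Previous results

Guo [2] developed the $L^\infty$ theory in bounded domains under angular cutoff. Duan, Liu, Sakamoto and Strain [1] posed the problem without cutoff. They proved well-posedness in a Wiener algebra on the torus and in a flat channel.

*Without boundaries,* global solutions for small $L^\infty$ perturbations were constructed by Alonso, Morimoto, Sun and Yang [3] and by Silvestre and Snelson [4]. Henderson, Snelson and Tarfulea [5] constructed local solutions for large bounded data, and proved uniqueness for Hölder data without vacuum. For certain soft potentials, Deng and Sakamoto [6] proved uniqueness when one solution has a Gaussian lower bound and logarithmic regularity in $L^\infty_x$; the other solution may be unbounded. Small data in critical spaces are treated in [7].

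*In general domains,* Deng [8] proved global existence and decay near $\mu$ in $C^3$ domains, for inflow and for accommodation coefficient in $(0,1)$. Ouyang and Silvestre [9] proved conditional $L^\infty$ bounds. To our knowledge, uniqueness in a general domain was open even for small smooth data, as was existence for pure diffuse reflection.

*For the Landau equation,* see [10] for specular reflection and [11] for existence under the Maxwell law. Ouyang and Wu [12] proved well-posedness near $\mu$ with inflow or diffuse reflection, for compatible $C^5$ data; see also [13]. In the whole space, Wang [14] proved uniqueness of large uniformly continuous solutions.

### 1.3. The idea

The difference $h$ of two solutions is driven by a source $Q(h,F)$. In the energy estimate, this source costs roughly
$$\iint\Big(\int|h|\,dv\Big)^2\,\|F\|_{H^s_v}^2\,dx\,dt .$$
Pointwise bounds on $\|F\|_{H^s_v}$ degenerate at $t=0$ and at the wall. We instead treat $\|F\|^2_{H^s_v}\,dx\,dt$ as a measure.

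Boundedness of $F$ shows that a space-time ball of radius $\ell$ has mass $O(\ell^3)$, which is exactly critical. Section 3 gains a small power of $\ell/t$, without using any regularity at grazing velocities. Section 4 converts this into a bound by the kinetic energy norm of $h$. That bound is still critical as $t\to0$, and Section 5 obtains the missing smallness from cancellation in velocity averages.

**Conventions.** Constants $C$ and small exponents $\alpha,\delta>0$ may change from line to line. They depend only on $B,q,A,\Omega$ and (1.1). We write $\|g\|_{H^r_j}=\|\langle v\rangle^jg\|_{H^r}$, and similarly $L^2_j$ and $L^\infty_j$. The Gagliardo seminorm of order $s$ on $E$ is $[g]_E$. Boundary norms are $L^2$ norms for $|v\cdot n|\,dv\,dS\,dt$.

We set $p=1/(2s)$. The cutoff $\chi$ equals $1$ on the unit ball and vanishes outside its double. We fix $d\in C^2_b(\mathbb R^3)$, equal to the signed distance near $\partial\Omega$, with $\Omega=\{d>0\}$ and $|\nabla d|\le1$. We extend the normal by $n=-\nabla d$. On the torus, functions are regarded as periodic and all boundary terms are omitted.

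## 2. Collision estimates

Let $z=v-v_*$, and let $S_\theta,C_\theta,T_\theta$ be the sine, cosine and tangent of $\theta/2$. For a unit vector $e\perp z$,
$$v'=v-S_\theta^2z+S_\theta C_\theta|z|e,\qquad v^\sharp:=v+T_\theta|z|e .$$
Fix $\theta$ and average over $e$. In polar coordinates, the substitutions $v\mapsto v'$, $v_*\mapsto v'$ and $v_*\mapsto v^\sharp$ multiply integrals against $|z|^\gamma$ by $C_\theta^{-3-\gamma}$, $S_\theta^{-3-\gamma}$ and $T_\theta^{-3-\gamma}$ respectively (cf. [15]). Hence, for smooth $g$,
$$Q(f,g)(v)=\iint f_*B\,[C_\theta^{-3-\gamma}g(v^\sharp)-g(v)]\,d\sigma\,dv_*. \tag{2.1}$$
In particular, $Q(f,1)=c_ba_f$, where $a_f=f*|\cdot|^\gamma$ and $c_b>0$ is a constant.

Put $\mathcal L_f\psi=\iint f_*B(\psi'-\psi)\,d\sigma\,dv_*$. Suppose $|f|\le\langle v\rangle^{-6}$ and $|\nabla^i\psi|\le\vartheta^{-i}$ for $i\le2$, where $\vartheta\le1$. Taylor's formula and averaging over $e$ give
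$$|\mathcal L_f\psi|+|Q(f,\psi)|\lesssim\langle v\rangle^2\vartheta^{-2s}. \tag{2.2}$$
Expanding a square gives
$$2\langle Q(f,g),\psi g\rangle=-\int f_*\psi'(g'-g)^2d\beta+\int g^2(\mathcal L_f\psi+c_ba_f\psi)\,dv. \tag{2.3}$$

Now let $0\le f\le A\langle v\rangle^{-q}$ and $\int f\ge A^{-1}$. We use the following weak form of the standard coercivity estimate ([15], [16, §2], [17]):
$$\|g\|_{H^s_{-2}}^2\lesssim\int f_*(g'-g)^2d\beta+\|g\|^2_{L^2_1}. \tag{2.4}$$

Let $W=\langle v\rangle^k$, with $k$ an integer. We have
$$\langle v'\rangle^2=C_\theta^2\langle v\rangle^2+S_\theta^2\langle v_*\rangle^2+2S_\theta C_\theta|z|\,e\cdot v,\qquad |z||e\cdot v|\le|v||v_*|.$$
Take the $k$th power and average over $e$. The result is at most $C_\theta^{2k}W^2+CS_\theta^2\langle v\rangle^{2k-2}\langle v_*\rangle^{2k}$. This gives the Povzner inequality
$$\mathcal L_fW^2\le(C-\lambda_ka_f)W^2,\qquad\lambda_k=\int b\,(1-C_\theta^{2k})\,d\sigma. \tag{2.5}$$
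Also, $\langle v'\rangle\le2\langle v\rangle+S_\theta|v_*|$, so
$$\langle v'\rangle\le\max\{12\langle v\rangle,\tfrac65S_\theta\langle v_*\rangle\}. \tag{2.6}$$
As $k\to\infty$, we have $\lambda_k\to\infty$ and $\epsilon_k:=\int b\,(\frac65S_\theta)^kS_\theta^{-(3+\gamma)/2}d\sigma\to0$. **Fix $k\ge13$ with $\lambda_k\ge c_b+2\epsilon_k$, and let $q_0\ge4k+50$.**

Take a dyadic partition $1=\sum_\varrho\phi_0(z/\varrho)$, with $\phi_0$ radial and supported in $\frac12\le|z|\le2$. For a small absolute constant $\theta_0$, set
$$B_\varrho=\phi_0(z/\varrho)\,\mathbf 1_{\theta\le\theta_0\min(1,1/\varrho)}B,\qquad B^\circ=\sum_\varrho B_\varrho,\qquad B^\bullet=B-B^\circ .$$
Define $Q_\varrho,Q^\circ,Q^\bullet$ accordingly. On the support of $B^\circ$ we have $|v'-v|\le1$.

**Lemma 2.1.** Let $\mathcal B$ be the ball of radius $2\varrho$ about $v_*$, and let $I_\varrho(v_*)=\langle Q_\varrho(\delta_{v_*},g),\psi\rangle$.

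(a) $|I_\varrho|\lesssim\varrho^\kappa[g]_{\mathcal B}[\psi]_{\mathcal B}+\varrho^{\gamma-3}\int_{\mathcal B}|g|\int_{\mathcal B}|\psi|$.

(b) If $\varrho>\frac14$, then $|I_\varrho|\lesssim_j\varrho^{-1}\langle v_*\rangle^3\|g\|_{H^s_{j+3}}\|\psi\|_{H^s_{-j}}$.

(c) If $R^{-1}\le\varrho\le R$ and $|v_*|,|\tilde v_*|\le2R$, then
$$|I_\varrho(v_*)-I_\varrho(\tilde v_*)|\lesssim R^C|v_*-\tilde v_*|^\delta\|g\|_{H^s(B_{5R})}\|\psi\|_{H^s(B_{5R})}.$$

*Proof.* Rescale to $\varrho=1$. After a finite partition of unity in $z$, we can choose $e$ smoothly in $z$ for each azimuth. Pair $e$ with $-e$. The operator acting on $\psi$ is then an average of operators
$$\mathcal A=\int_0^{\theta_1}E_\theta\,b\sin\theta\,d\theta,\qquad E_\theta=U_\theta+U_{-\theta}-2U_0,\qquad U_\theta\psi=a(z)\psi(v'),$$
with $\theta_1\le\theta_0$ and $a\in C_c^\infty$.

Near $\operatorname{supp}a$, the maps $v\mapsto v'$ are diffeomorphisms. They depend smoothly on $\theta$ and equal the identity at $\theta=0$. Thus $E_\theta$ and $E_\theta^*$ are bounded on $L^2$ and are $O(\theta^2)$ from $H^2$ to $L^2$. Likewise, $\mathcal A^*1$ is bounded.

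For inhomogeneous Littlewood–Paley projections $\Pi_N$, it follows that
$$\|\mathcal A\Pi_N\|+\|\mathcal A^*\Pi_N\|\lesssim\int\min(1,\theta^2N^2)\theta^{-1-2s}d\theta\lesssim N^{2s}.$$
Hence $\|\Pi_{N'}\mathcal A\Pi_N\|\lesssim\min(N,N')^{2s}$, and Schur's test gives $\mathcal A:H^s\to H^{-s}$.

Only values on $\mathcal B$ enter $I_\varrho$. Subtract the means of $g$ and $\psi$ there, using $\mathcal A1=0$ and the bound on $\mathcal A^*1$. Poincaré's inequality and rescaling give (a).

For (b), decompose $g$ on unit balls and localize $\psi$ to their unit neighbourhoods. Apply (a), using $\kappa\le2$ and $\varrho\lesssim\langle v\rangle\langle v_*\rangle$.

For (c), note that $\nabla_{v_*}E_\theta$ is $O(\theta)$ from $H^1$ to $L^2$. Moving $v_*$ by $r\le1$ therefore changes $\mathcal A\Pi_N$ by at most
$$C\int\min(1,\theta^2N^2,r\theta N)\theta^{-1-2s}d\theta\lesssim r^{2\delta}N^{2s}.$$
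Apply Schur's test with the bound $\min(r^{2\delta}N^{2s},N'^{2s})$. ∎

Since $\int B^\bullet d\sigma\lesssim|z|^\gamma\langle z\rangle^{2s}$, Cauchy–Schwarz with weight $\langle v_*\rangle^4\langle z\rangle^2$ and the substitution $v\mapsto v'$ give
$$\iiint B^\bullet|f_*g|(|\psi|+|\psi'|)\lesssim\min\{\|f\|_{L^2_4}\|g\|_{L^\infty_6},\ \|f\|_{L^\infty_6}\|g\|_{L^2_4}\}\,\|\psi\|_{L^2}. \tag{2.7}$$
For small $\varrho$, integrating (a) in $v_*$ produces the summable factors $\varrho^{\kappa+3}$ and $\varrho^{\gamma+3}$. Also, $\langle v'\rangle\le\langle v\rangle\langle v_*\rangle$. So for $|f|\lesssim\langle v\rangle^{-q}$ and $0\le j\le q-6$,
$$\|Q^\circ(f,g)\|_{H^{-s}_j}\lesssim\|g\|_{H^s_{j+3}},\qquad\|Q^\bullet(f,g)\|_{L^2_j}+\|Q^\bullet(g,f)\|_{L^2_j}\lesssim\|g\|_{L^2_{j+4}}. \tag{2.8}$$
These bounds are uniform under angular truncation, which justifies (2.3) for $H^s$ functions. They also show that a bounded solution has $YF\in L^2H^{-s}_{\rm loc}$.

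**Lemma 2.2 (Green's formula).** Let $f$ be bounded, with $f\in L^2H^s_{\rm loc}$ and $Yf\in L^2H^{-s}_{\rm loc}$, where "loc" refers to $v$ only. Then $f\in C_tL^2_{\rm loc}$, and $f$ has a trace on $\Sigma$ bounded by $\|f\|_\infty$. For two such functions, one with compact support in $v$,
$$\int\langle Yf,g\rangle+\langle Yg,f\rangle=\Big[\iint fg\Big]_{t_1}^{t_2}+\int_\Sigma fg\;v\cdot n .$$
The corresponding chain rule holds for $C^{1,1}$ functions of $f$.

*Proof.* Use a partition of unity in $(t,x)$, translate inwards, mollify in $(t,x)$, and then mollify in $v$. The smooth approximations are uniformly bounded and converge in the stated norms.

Apply the classical formula to the square of a difference of approximations, multiplied by $v\cdot n(x)$ and a cutoff in $(t,v)$. This shows that the traces converge locally in $L^2((v\cdot n)^2)$. Being bounded, they also converge locally in $L^2(|v\cdot n|)$. The classical formula then gives convergence in $C_tL^2_{\rm loc}$, and we pass to the limit. ∎

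## 3. The dissipation does not concentrate

Let $F$ be a bounded solution. Define the following functions, extended by zero outside $(0,T)\times\Omega$:
$$\mathcal E_F=\int_{|u-v|<1}\frac{|F(u)-F(v)|^2}{|u-v|^{3+2s}}du,\qquad\nu=\langle v\rangle^{2k+12}(\mathcal E_F+F^2),\qquad\bar\nu=\int\nu\,dv\asymp\|F\|^2_{H^s_{k+6}}.$$

**Lemma 3.1.** Let $0\le\zeta\le1$ be smooth and compactly supported in $[t_1,t_2]\times\mathbb R^3\times\{|v|\lesssim R\}$. Suppose $Y\zeta=0$ and $|\nabla_v^i\zeta|\lesssim\vartheta^{-i}$ for $i\le2$, where $\vartheta\le1\le R$. Then for any constant $c\in[0,A]$,
$$\int\zeta^2\mathcal E_F\lesssim R^6\Big(\|\zeta(F-c)(t_1)\|_{L^2}^2+\|\zeta(F-c)\|^2_{\Sigma_-}+\vartheta^{-2s}|\operatorname{supp}\zeta|\Big).$$
If $c=0$ and $\langle v\rangle\asymp R$ on the support, the last term may be multiplied by $R^{-q/2}$.

*Proof.* The function $g=F-c$ solves $Yg=Q(F,g)+c\,c_ba_F$. Test with $\zeta^2g$, use (2.3), and apply (2.4) to $\zeta g$. To move $\zeta$ inside the differences, use
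$$\iint F_*B(\zeta'-\zeta)^2\,d\sigma\,dv_*=\mathcal L_F\zeta^2-2\zeta\mathcal L_F\zeta.$$

Fix $(t,x)$ and let $E=\operatorname{supp}\zeta(t,x,\cdot)$. By (2.2), the error terms supported in $E$ are $O(R^2\vartheta^{-2s}|E|\sup_Eg^2)$. The remaining error is $\int_{v\notin E}F_*g^2\zeta'^2d\beta$. With $f=\langle v\rangle^{-q/2}$, it is bounded by a constant times
$$\int_{E^c}\mathcal L_f\zeta^2=c_b\int a_f\zeta^2-\int_E\mathcal L_f\zeta^2\lesssim R^2\vartheta^{-2s}|E|.$$
When $c=0$ and $\langle v'\rangle\asymp R$, we have $F_*F^2\lesssim R^{-q/2}f_*$, which gives the improvement.

Finally, $\int\zeta^2\mathcal E_F\,dv\lesssim[\zeta g]^2_{\mathbb R^3}+\vartheta^{-2s}|E|\sup g^2$, with the supremum taken over the unit neighbourhood of $E$. ∎

**Lemma 3.2.** For $\ell\le1$, $\ell^p\le\vartheta\le1$ and any $(t_0,x_0)$,
$$\int_{\{|t-t_0|\le\ell,\ |x-x_0-(t-t_0)v|\le\vartheta\ell\}}\nu\lesssim(\vartheta\ell)^3\log(2/\vartheta).$$
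The part with $\langle v\rangle\asymp R$ satisfies this bound with an extra factor $R^{-4}$.

*Proof.* Apply Lemma 3.1 with $c=0$. Take for $\zeta$ the function $\chi\big((x-x_0-(t-t_0)v)/\vartheta\ell\big)$ times a cutoff to the shell. The initial and bulk terms contribute $O(R^{9-q/2}(\vartheta\ell)^3)$.

In the boundary term, integrate in $v$ first and use $|\partial\Omega\cap B_r|\lesssim r^2$. Its contribution is at most
$$CR^{12-2q}\int_0^\ell(r+\vartheta\ell)^2\min\{1,(\vartheta\ell/r)^3\}\,dr\lesssim R^{12-2q}(\vartheta\ell)^3\log(2/\vartheta).$$
Multiply by $R^{2k+12}$ and sum over dyadic $R$. The $F^2$ part of $\nu$ is bounded directly. ∎

In particular, $F\in L^2H^s_{k+6}$. This justifies the weighted energy identities below.

For $Z=(t,x,v)$, let
$$\mathcal Q_H(Z)=\{(\tilde t,\tilde x,\tilde v):-H<\tilde t-t\le0,\ |\tilde x-x-(\tilde t-t)v|<H^{1+p},\ |\tilde v-v|<H^p\}.$$
We use one known regularity result.

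**Proposition 3.3 (Imbert–Silvestre).** If $H\le1$ and $\mathcal Q_H(Z)\subset(0,T]\times\Omega\times\mathbb R^3$, then for $L\le H$,
$$\operatorname{osc}_{\mathcal Q_L(Z)}F\lesssim\langle v\rangle^C(L/H)^\alpha .$$

This is the Hölder estimate [18, Theorem 1.5], applied after the linear change of variables of [19, §5]. That change distorts cylinders only by powers of $\langle v\rangle$. It makes the kernel satisfy the hypotheses of [18] uniformly in $v$. For $\kappa\ge0$ this is [19, Theorem 5.1].

For $\kappa<0$, the upper bounds and cancellation conditions are verified in [5, Appendix A]. The lower bounds follow from the case $\gamma=0$ of [19]. Indeed, fix a ball $B_r$ containing half the mass of $F$ at every $(t,x)$. For large $v$, the kernel dominates $c|v|^\gamma$ times the $\gamma=0$ kernel generated by $F\mathbf 1_{B_r}$.

Write $Z\sim_L\tilde Z$ if $|v-\tilde v|\le L^p$ and $|t-\tilde t|+|x-\tilde x|\le L^{1+p}$.

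**Lemma 3.4.** Let $\lambda,\tau\in(0,1]$ and $Z\sim_L\tilde Z$, with $t,\tilde t\ge\tau$ and $|v|\le1/\lambda$. Suppose that either

(i) $x,\tilde x\in\overline\Omega$ and $v\cdot n(x)\ge\lambda$, or

(ii) $x,\tilde x\in\partial\Omega$ and $v\cdot n(x)\le-\lambda$.

Then $|F(Z)-F(\tilde Z)|\lesssim\lambda^{-C}(L/\tau)^\alpha$.

*Proof.* We may assume $L\le c\lambda^C\tau$, since otherwise the bound is trivial.

(i) First let $x,\tilde x\in\Omega$. Put $Z_u=(t-u,x-uv,v)$. For $u\le c\lambda^3$, Taylor's formula gives $d(x-uv)\ge\lambda u/2$. Since $1+p\ge\frac32$, the cylinder $\mathcal Q_H(Z_u)$ with $H=c\lambda^3u^{2/3}\tau^{1/3}$ lies in the domain when $u\le L$. Proposition 3.3 gives
$$|F(Z_u)-F(Z_{2u})|\lesssim\lambda^{-C}(u/\tau)^{\alpha/3}.$$
Summing over dyadic $u$ bounds $|F(Z)-F(Z_L)|$. The same argument applies to $\tilde Z$.

If $\tilde t\le t$, say, then $\tilde Z_L\in\mathcal Q_{4L/\lambda}(Z_L)$, and Proposition 3.3 compares these two points. Thus $F$ extends continuously to $\Sigma_+$. This extension is its trace, and the estimate passes to the limit.

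(ii) Apply (i) with a second parameter $\lambda_1$. The outgoing fluxes at $(t,x)$ and $(\tilde t,\tilde x)$ differ by at most $C\lambda_1^{-C}(L/\tau)^\alpha+C\lambda_1$. The last term accounts for grazing and large velocities. Optimize in $\lambda_1$. The specularly reflected points are related by $\sim_{CL/\lambda^2}$, so (i) applies to them too. Now use (1.1). ∎

**Proposition 3.5.** For every ball $\mathcal C_\ell\subset\mathbb R^4$ of radius $\ell\le\tau\le1$,
$$\int_{\mathcal C_\ell\cap\{t>\tau/2\}}\bar\nu\lesssim\ell^3(\ell/\tau)^\alpha .$$

*Proof.* Each velocity shell $\langle v\rangle\asymp R$ over $\mathcal C_\ell$ is covered by $CR^3$ sets from Lemma 3.2 with $\vartheta=1$. So the integral is $O(\ell^3)$, and velocities $|v|>R$ contribute $O(R^{-1}\ell^3)$. The term $F^2$ contributes $O(\ell^4)$.

We may therefore assume that $\varepsilon=\ell/\tau$ is small and that the centre $(t_0,x_0)$ lies in $(\tau/2,T)\times\Omega$. Let $\lambda=\varepsilon^a$ with $a>0$ small, let $1\le R\le\lambda^{-1/2}$, and put $d_1=\varepsilon^{3/4}\tau$.

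For $|y-x_0|\le CR\ell$ and $|v_0|\le R+1$, consider the thin tube
$$\zeta=\chi\Big(\frac{x-y-(t-t_0)v}{L^{1+p}}\Big)\chi\Big(\frac{v-v_0}{L^p}\Big),\qquad t_0-\ell_1\le t\le\min(t_0+\ell,T).$$
Its cross-section has volume comparable to $V=L^{3+6p}$. We choose $\ell_1$ and $L$ below so that $\ell\le\ell_1\le L$, $L^{1+p}\le\ell$, and each free trajectory in the tube enters the domain at most once.

Let $\omega$ be the oscillation of $F$ on the entrance set, which consists of the initial slice and the part of $\Sigma_-$ in the tube. Lemma 3.1, with $\vartheta=L^p$ and $c$ a value of $F$ on that set, gives
$$\int\zeta^2\mathcal E_F\lesssim R^6V(\omega^2+\ell_1/L). \tag{3.1}$$

*Case A: $d(x_0)\ge d_1$, or $\Omega=\mathbb T^3$.* Take $\ell_1=\ell$ and $L=\varepsilon^{7/8}\tau$. The tube does not meet the boundary. Proposition 3.3 with $H=cd_1/R$ gives $\omega\lesssim R^C\varepsilon^{\alpha/8}$.

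*Case B: $d(x_0)<d_1$.* Put $n_0=n(x_0)$. For the grazing velocities $|v\cdot n_0|\le4\lambda$, use Lemma 3.1 with $c=0$, $\vartheta=\lambda$ and the cutoff
$$\chi\Big(\frac{x-x_0-(t-t_0)v}{2R\ell}\Big)\chi(v/R)\,\chi(v\cdot n_0/4\lambda).$$
They contribute $O(R^C\lambda\ell^3)$.

For $|v_0\cdot n_0|\ge3\lambda$, take $\ell_1=4d_1/\lambda$ and $L=\varepsilon^{2/3}\tau$. Throughout the tube, $v\cdot n(x)$ has one sign and modulus at least $\lambda$. If the sign is positive, the entrance set lies in the initial slice, and Lemma 3.4(i) applies.

If the sign is negative, $d$ increases along trajectories at rate at least $\lambda$. The initial slice is then outside $\overline\Omega$, so the entrance set lies in $\Sigma_-$. Two trajectories in the tube stay within $CL^{1+p}$ of each other. Their entrance times and positions therefore differ by at most $C\lambda^{-2}L^{1+p}$, and Lemma 3.4(ii) applies. For either sign, $\omega\lesssim\lambda^{-C}\varepsilon^{2\alpha/3}$.

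Integrate (3.1) in $(y,v_0)$ and divide by $V$. The total is
$$\lesssim\ell^3\big(R^{-1}+R^C\lambda+\lambda^{-C}\varepsilon^\delta\big),$$
with $\delta$ and the exponents $C$ independent of $a$. Choose $a$ small, and then choose $R$ to be a small power of $1/\lambda$. ∎

## 4. A kinetic Kato inequality

The next lemma is a kinetic analogue of the form bound for Schrödinger potentials in the Kato class.

Let $\Xi_r$ be the stable process with generator $-(-\Delta)^s$. The variable $\int_0^r\Xi$ has characteristic function $\exp(-r^{1+2s}|\xi|^{2s}/(1+2s))$. Its density therefore satisfies the standard stable bound
$$P_r(y)\lesssim r^{-3(1+p)}\langle y/r^{1+p}\rangle^{-3-2s}.$$
For $I=(t_1,t_2)$ with $|I|\le1$, and $V\ge0$ on $I\times\Omega\times\mathbb R^3$, define
$$\mathcal K(V)=\sup_{t\in I,\,x}\int V(\tilde t,y,w)\,P_{|\tilde t-t|}\big(y-x-(\tilde t-t)w\big)\,dw\,dy\,d\tilde t,$$
$$\mathcal N_I(h)^2=\sup_I\|h(t)\|_{L^2}^2+\|h\|^2_{L^2H^s}+\|Yh\|^2_{L^2H^{-s}}+\|h\|^2_\Sigma .$$
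All norms in $\mathcal N_I$ are taken over $I$.

**Lemma 4.1.** If $\langle v\rangle^3h$ is bounded and $\mathcal N_I(h)<\infty$, then
$$\Big\|\int V^{1/2}|h|\,dv\Big\|_{L^2(I\times\Omega)}\lesssim\mathcal K(V)^{1/2}\mathcal N_I(h).$$

*Proof.* Let $m\in C_c^\infty(I\times\Omega\times\mathbb R^3)$, and let $0\le\Phi\in C_b^\infty(\mathbb R^3)$ vanish exactly on $\overline\Omega$. With $X_r=x+rv+\int_0^r\Xi$, put
$$\psi_N(t,x,v)=\mathbb E\int_0^{t_2-t}m(t+r,X_r,v+\Xi_r)\,e^{-N\int_0^r\Phi(X)}dr .$$
Write $\mathcal Gm=\psi_0$. The operator $\mathcal G$ preserves positivity and is bounded on $L^2$.

The function $\psi_N$ is smooth in $(x,v)$ and vanishes at $t_2$. By the Feynman–Kac formula, it solves $-Y\psi_N+(-\Delta_v)^s\psi_N=m$ for $x\in\Omega$. Also, $|\psi_N|\le\mathcal G|m|\lesssim_m\langle v\rangle^{-3-2s}$.

A path starting on $\Sigma_+$ leaves $\overline\Omega$ immediately. Hence $\|\psi_N\|_{\Sigma_+}\to0$ by dominated convergence. The energy identity in $\Omega$ gives
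$$\sup_I\|\psi_N(t)\|_{L^2}^2+\|\psi_N\|^2_{L^2H^s}+\|\psi_N\|_\Sigma^2\lesssim\int|m|\,\mathcal G|m|+o(1).$$
Green's formula for $h\psi_N$ then yields
$$\Big|\int mh\Big|\lesssim\Big(\int|m|\,\mathcal G|m|\Big)^{1/2}\mathcal N_I(h).$$
By density, this holds for all $m\in L^2$.

Now suppose $|m|\le u(t,x)V^{1/2}$. At two points $(t,x,v)$ and $(t+r,y,w)$, the product of the values of $|m|$ is at most
$$\tfrac12u(t,x)^2V(t+r,y,w)+\tfrac12u(t+r,y)^2V(t,x,v).$$
Integrating the transition density in $w$ gives $P_r(y-x-rv)$. Integrating it in $v$ gives $P_r(y-x-rw)$, because $\int_0^r\Xi-r\Xi_r$ has the same law as $\int_0^r\Xi$. Thus $\int|m|\,\mathcal G|m|\le\mathcal K(V)\|u\|_{L^2}^2$. Truncation and duality finish the proof. ∎

From now on, $I=(\tau/2,\tau)$ with $\tau\le\min(1,T)$. Define
$$V_0=\langle w\rangle^{-4}\bar\nu,\qquad V_\varrho=\langle w\rangle^{-4}\int_{|v-w|<2\varrho}\nu\,dv\quad(0<\varrho\le\tfrac14).$$
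Let $U_\epsilon$ be the $3\epsilon\tau$-neighbourhood of $\partial(I\times\Omega)$.

**Lemma 4.2.** We have
$$\mathcal K(V_0)\lesssim1,\qquad \mathcal K(V_0\mathbf 1_{U_\epsilon})\lesssim\epsilon^{\alpha/2},\qquad \mathcal K(V_\varrho)\lesssim\varrho^3\log^2(2/\varrho).$$

*Proof.* Split into dyadic ranges $|r|\asymp\ell\le\tau$, where $r=\tilde t-t$. Since
$$\int\langle w\rangle^{-4}P_{|r|}(y-rw)\,dw\lesssim\ell^{-3}\langle y/\ell\rangle^{-3-s},$$
Proposition 3.5 bounds the contribution of each range to $\mathcal K(V_0)$ by $C(\ell/\tau)^\alpha$.

For $\ell\ge\epsilon\tau$, the set $U_\epsilon\cap\mathcal C_\ell$ is covered by $C(\ell/\epsilon\tau)^3$ balls of radius $\epsilon\tau$. So each range contributes at most $C\min(\ell/\tau,\epsilon)^\alpha$ to $\mathcal K(V_0\mathbf 1_{U_\epsilon})$.

Finally, with $\vartheta=\max(\varrho,\ell^p)$,
$$\int_{|w-v|<2\varrho}P_{|r|}(y-rw)\,dw\lesssim\varrho^3(\vartheta\ell)^{-3}\big\langle(y-rv)/\vartheta\ell\big\rangle^{-3-2s}.$$
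By Lemma 3.2 and $V_\varrho\le V_0$, each range contributes at most $C\min\{\varrho^3\log(2/\varrho),(\ell/\tau)^\alpha\}$ to $\mathcal K(V_\varrho)$. Sum over $\ell$ in all three cases. ∎

## 5. Velocity averages of a difference

Let $F,G$ be bounded solutions with the same initial datum. Put $h=F-G$ and $M=(F+G)/2$. Then
$$Yh=Q(M,h)+Q(h,M),\qquad h(0)=0,\qquad h=\mathcal Rh\ \text{ on }\Sigma_- .$$
Let $\nu$ now denote the sum of the densities for $F$ and $G$, and put $\mathcal N(\tau)=\mathcal N_{(0,\tau)}(\langle v\rangle^6h)$.

**Proposition 5.1.** Let $R\ge1$ and $\phi\in C_c^\infty(B_R)$ with $\|\phi\|_{C^2}\le1$. Then $\bar h=\int h\phi\,dv$ satisfies
$$\int_{I\times\Omega}\bar\nu\,\bar h^2\lesssim R^C\tau^\delta\mathcal N(\tau)^2 .$$

*Proof.* Let $\Lambda=\tau^{-\delta_1}$ and $\epsilon=\tau^{\delta_2}$, where $0<\delta_2\ll\delta_1\ll1$ are chosen at the end. Lemmas 4.1 and 4.2 bound the left side by $C\mathcal N^2$. We may therefore assume that $\tau$ is small and $R\le\Lambda$. By the same lemmas, $U_\epsilon$ contributes at most $C\epsilon^{\alpha/2}\mathcal N^2$.

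*Step 1: velocity averaging.* Choose $\zeta(t,x)$ compactly supported in $I\times\Omega$, with $|\nabla\zeta|\lesssim1/\epsilon\tau$, and equal to $1$ at distance at least $2\epsilon\tau$ from $\partial(I\times\Omega)$. We claim
$$\|\zeta\bar h\|^2_{\dot H^{1/2}_{t,x}}\lesssim R^C\epsilon^{-1}\mathcal N^2. \tag{5.1}$$
Put $f=\zeta\phi h$. Then $Yf=g=g_0+g_1$, where $g_0=(Y\zeta)\phi h$ and $g_1=\zeta\phi Yh$. Since $\|h\|_{L^2_{t,x,v}}\le\tau^{1/2}\mathcal N$,
$$\|f\|_{L^2}\|g_0\|_{L^2}+\|f\|_{L^2H^s}\|g_1\|_{L^2H^{-s}}\lesssim R\epsilon^{-1}\mathcal N^2.$$
The Fourier transform in $(t,x)$ gives $i(\omega+\xi\cdot v)\hat f=\hat g$. It suffices to show
$$(|\omega|+|\xi|)\Big|\int\hat f\,dv\Big|^2\lesssim R^C\big(\|\hat f\|_{L^2}\|\hat g_0\|_{L^2}+\|\hat f\|_{H^s}\|\hat g_1\|_{H^{-s}}\big).$$

If $|\omega|>4R|\xi|$, test the equation with $\chi(v/R)/(\omega+\xi\cdot v)$. Otherwise, integrate over planes orthogonal to $\xi$, which costs a factor $CR$ in each norm. Then take the Fourier transform in the remaining velocity variable. This gives $(i\omega-|\xi|\partial_\eta)\tilde f=\tilde g$, and hence $|\xi||\tilde f(0)|^2\le2\int|\tilde f||\tilde g|\,d\eta$. This proves (5.1).

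*Step 2: removing small scales.* Let $\Gamma_\ell$ be an even mollifier in $(t,x)$ supported in the ball of radius $\ell$. For any function $a(t,x)$, the square of $(\Gamma_\ell-\Gamma_{\ell/2})*a$ at the centre of $\mathcal C_\ell$ is at most
$$C\ell^{-3}\iint_{\mathcal C_\ell\times\mathcal C_\ell}\frac{|a(y_1)-a(y_2)|^2}{|y_1-y_2|^5}\,dy_1\,dy_2.$$
By Proposition 3.5, its integral against $\bar\nu$ over $I\times\Omega$ is $O((\ell/\tau)^\alpha\|a\|^2_{\dot H^{1/2}})$. Fix $\ell=\epsilon^{2/\alpha}\tau$ and sum over smaller dyadic scales. With (5.1), this gives
$$\int_{(I\times\Omega)\setminus U_\epsilon}\bar\nu\,|\bar h-\Gamma_\ell*\bar h|^2\lesssim R^C\epsilon\,\mathcal N^2. \tag{5.2}$$

*Step 3: the mollified average is small.* Fix $(t_0,x_0)\in(I\times\Omega)\setminus U_\epsilon$ and put $m=\Gamma_\ell(t-t_0,x-x_0)\phi(v)$. Let $K$ denote any quantity of the form $C(R/\epsilon)^C$. Let $\mathsf e(E)$ be the part of $\|Yh\|^2_{L^2H^{-s}}+\|\langle v\rangle^6h\|^2_\Sigma$ coming from $0<t<\tau$ and $x\in E$. We claim
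$$\Big|\int mh\Big|^2\le K(\Lambda^{-8}+\Lambda^C\tau)\,\tau^{-3}\,\mathsf e(B_{C\Lambda\tau}(x_0)). \tag{5.3}$$

Suppose $Y\psi=-m$ and $\psi(\tau)=0$ for $x\in\Omega$. Since $h(0)=0$, Green's formula gives
$$\int mh=\int\langle Yh,\psi\rangle-\int_{\Sigma_+}h\,(\psi-\mathcal R^*\psi)\,v\cdot n, \tag{5.4}$$
where
$$\mathcal R^*\psi=(1-\iota)\psi(R_xv)+\int D(x,u)\psi(u)(u\cdot n)_-\,du.$$

Start with $\psi^0=\int_0^\infty m(t+r,x+rv,v)\,dr$. For $t\ge-\tau$, it is supported in $|x-x_0|\le3R\tau$ and $t\le\tau-2\epsilon\tau$, and
$$|\psi^0|+|\nabla_v\psi^0|+\tau|\nabla_{t,x}\psi^0|\le K\tau^{-3}. \tag{5.5}$$
If $x_0$ is farther than $3R\tau$ from $\partial\Omega$, then (5.4) with $\psi=\psi^0$ proves (5.3).

Otherwise, place the nearest boundary point at the origin, with $n(0)=e_1$. The support of $m$ lies in $\{x_1<0\}$. Let $\psi^1$ be the mirror image of $\psi^0$ under $(x_1,v_1)\mapsto(-x_1,-v_1)$. Near the origin, $\Omega\subset\{x_1\le C|x|^2\}$. So the mirror image of $m$ vanishes in $\Omega$, and $Y\psi^1=0$ there.

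On the plane $x_1=0$, put
$$J(t,x)=\int D(0,u)\psi^0(t,x,u)(u_1)_-\,du,$$
multiplied by a smooth cutoff equal to $1$ for $t\ge0$ and to $0$ for $t\le-\tau$. Let $\chi_1(v)$ be a cutoff equal to $1$ on $\{v_1\ge2\Lambda^{-4},|v|\le\Lambda\}$ and supported in $\{v_1\ge\Lambda^{-4},|v|\le2\Lambda\}$. Define
$$\psi=\psi^0+(1-\iota(0))\psi^1+\chi_1(v)\,J\Big(t-\frac{x_1}{v_1},\,x-\frac{x_1}{v_1}v\Big).$$
For $0\le t\le\tau$, this function is supported in $|x|\le C\Lambda\tau$ and satisfies (5.5) with $K\Lambda^C$ in place of $K$. We have $Y\psi=-m$ in $\Omega$. We also have $\psi(\tau)=0$ in $\Omega$, because on the support of the last term $x_1/v_1\le C\Lambda^6\tau^2<\epsilon\tau$.

For the flat boundary, with $\iota$ and $D$ frozen at the origin, the defect $\psi-\mathcal R^*\psi$ is exactly $(\chi_1-1)J$. On the relevant part of the true boundary, $|x_1|\lesssim\Lambda^2\tau^2$, while $n$, $\iota$ and $D$ vary by $O(\Lambda\tau)$. Therefore
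$$\psi-\mathcal R^*\psi=(\chi_1-1)J(t,0,x_2,x_3)+O(K\Lambda^C\tau^{-2}).$$
Now use
$$\|J\|^2_{L^2}\le K\tau^{-3},\qquad \|\psi\|^2_{L^2H^s}\le K\Lambda^C\tau^{-2},\qquad\int(1-\chi_1)^2\langle v\rangle^{-12}(v\cdot n)_+dv\lesssim\Lambda^{-8}+\Lambda\tau.$$
Cauchy–Schwarz in (5.4) proves (5.3).

*Conclusion.* By Proposition 3.5, the mass of $\bar\nu$ on $I\times B_{C\Lambda\tau}$ is $O(\Lambda^3\tau^3)$. Integrate (5.3) against $\bar\nu(t_0,x_0)$, and add (5.2) and the contribution of $U_\epsilon$:
$$\int\bar\nu\,\bar h^2\lesssim\big[R^C\epsilon^{\alpha/2}+(R/\epsilon)^C(\Lambda^{-5}+\Lambda^C\tau)\big]\mathcal N^2 .$$
Choose $\delta_1$ small and then $\delta_2$ smaller. ∎

## 6. Proof of Theorem 1

For $t\le\min(1,T)$, put
$$X(t)=\|Q^\circ(h,M)\|_{L^2((0,t)\times\Omega;\,H^{-s}_{k+3})}.$$
This is finite by (2.8) and Lemma 3.2. We prove
$$\mathcal N(t)\lesssim X(t)\lesssim t^\delta\mathcal N(t). \tag{6.1}$$

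**The first inequality.** Let $u=Wh$. By (2.3) and (2.5),
$$2\langle Q(M,h),W^2h\rangle\le-\int M_*W'^2(h'-h)^2d\beta-(\lambda_k-c_b)\int a_Mu^2+C\|u\|_{L^2}^2 .$$
By (2.6), (2.7), Cauchy–Schwarz and the substitution $v_*\mapsto v'$,
$$\langle Q^\bullet(h,M),W^2h\rangle\le C\|u\|_{L^2}^2+\int(\tfrac65S_\theta)^kM|u_*||u'|\,d\beta\le C\|u\|_{L^2}^2+\epsilon_k\int a_Mu^2 .$$
By the choice of $k$, the terms containing $a_M$ have a nonpositive sum.

Apply (2.4) to $\langle v\rangle^{k-1}h$, using $|\langle v'\rangle^{k-1}-\langle v\rangle^{k-1}|\lesssim S_\theta|z|(\langle v\rangle\langle v_*\rangle)^{k-2}$. This gives
$$\|h\|^2_{H^s_{k-3}}\lesssim\int M_*W'^2(h'-h)^2d\beta+\|u\|_{L^2}^2 .$$

For the boundary term, we separate nearly grazing velocities, as in the cutoff theory [2]. Choose a cutoff $\chi_2(x,v)$, compactly supported in $\{v\cdot n(x)>0\}$ and equal to $1$ on a sufficiently large part of that set. The boundary law and Cauchy–Schwarz give
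$$\|u\|_{\Sigma_-}\le(1-\iota_0/2)\|u\|_{\Sigma_+}+C\|\chi_2^{1/2}h\|_{\Sigma_+}.$$
For a large constant $K$, the weight $\Psi=W^2+K\chi_2$ therefore satisfies $\int_\Sigma\Psi h^2\,v\cdot n\gtrsim\|u\|_\Sigma^2$.

Test the equation with $\Psi h$. The term $Q^\circ(h,M)$ contributes at most $CX\|h\|_{L^2H^s_{k-3}}$. By (2.2), (2.3) and (2.7), all other bulk terms involving $\chi_2$ are bounded above by $C\|u\|_{L^2}^2$. Gronwall's inequality gives
$$\sup_{(0,t)}\|u\|_{L^2}+\|h\|_{L^2H^s_{k-3}}+\|u\|_\Sigma\lesssim X(t).$$
Since $k\ge13$, (2.8) also gives $\|Yh\|_{L^2H^{-s}_6}\lesssim X(t)$. Hence $\mathcal N(t)\lesssim X(t)$.

**The second inequality.** Let $\|\cdot\|_\tau$ be the norm of $L^2(I\times\Omega;H^{-s}_{k+3})$, with $I=(\tau/2,\tau)$. For any $f$ with $|f|\le|h|$, Lemma 2.1(a,b) gives
$$\|Q_\varrho(f,M)\|_{H^{-s}_{k+3}}\lesssim\begin{cases}\varrho^\kappa\int V_\varrho^{1/2}|f|\,dw+\varrho^{\gamma+3}\|h\|_{L^2_v},&\varrho\le\frac14,\\[2pt] \varrho^{-1}\int V_0^{1/2}\langle w\rangle^5|f|\,dw,&\varrho>\frac14.\end{cases}$$
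Apply Lemmas 4.1 and 4.2 to $\langle w\rangle^6h$. For small $\varrho$, the first term produces the factor $\varrho^{\kappa+3/2}\log(2/\varrho)$. This is where $\kappa>-\frac32$ is used. We obtain
$$\|Q_\varrho(h,M)\|_\tau\lesssim\min(\varrho,\varrho^{-1})^\delta\mathcal N(\tau).$$
If $f$ is supported in $|w|\ge R$, the same bound holds for $Q_\varrho(f,M)$ with the extra factor $R^{-1}+\tau^{1/2}$.

It remains to treat $R^{-1}\le\varrho\le R$ and velocities $|w|\lesssim R$. Take a smooth partition of unity $(\phi_i)$ on $B_R$, at scale $r$, with centres $w_i$. Put $\bar h_i=\int\phi_ih\,dv$. By Lemma 2.1(c),
$$\|Q_\varrho(\phi_ih,M)-\bar h_i\,Q_\varrho(\delta_{w_i},M)\|_{H^{-s}_{k+3}}\lesssim R^Cr^\delta\bar\nu^{1/2}\int\phi_i|h|\,dv .$$
Choose $r$ to be a sufficiently large power of $1/R$. By Lemmas 4.1 and 4.2, these errors total at most $CR^{-1}\mathcal N(\tau)$ in $\|\cdot\|_\tau$.

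There are at most $CR^C$ main terms, each bounded pointwise by $CR^C|\bar h_i|\bar\nu^{1/2}$. Proposition 5.1 applies to them. Thus
$$\|Q^\circ(h,M)\|_\tau\lesssim(R^{-\delta}+\tau^{1/2}+R^C\tau^\delta)\,\mathcal N(\tau).$$
Take $R$ to be a small power of $1/\tau$, and sum over $\tau=2^{-j}t$. This proves (6.1).

By (6.1), $h=0$ on an interval whose length depends only on the fixed constants. Iterating gives $F=G$ on $[0,T]$.

For continuous dependence, Proposition 3.3 makes $(F_n)$ locally precompact, and Lemma 3.2 bounds it in $L^2H^s$. Along a subsequence, the traces converge weak-$*$. Passing to the limit in Green's formula shows that every limit is a bounded solution with datum $F(0)$. By uniqueness, it equals $F$. ∎

## 7. Proof of Theorem 2

We combine barriers, as in [4, 24], with the use of entropy in place of an energy estimate, as in [23]. In this section, $w=\langle v\rangle^{-q}$ and $\|f\|_q=\sup|f|/w$. We enlarge $q_0$ if necessary.

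**Lemma 7.1.** The following hold uniformly when $b$ is restricted to $\theta\ge\theta_1$, for $0\le\theta_1\le\pi/4$.

(a) If $g=w$, $g=\mu$ or $g\in C_c^2$, then $|Q(f,g)|\le C_{q,g}\|f\|_q\langle v\rangle^\gamma w$.

(b) There are $\lambda_*,R_0,\eta_0>0$ such that, for $|v|\ge R_0$,
$$|Q(f,\mu)|\le\lambda_*\|f\|_q\langle v\rangle^\gamma w,\qquad Q(\mu+f,w)\le-2\lambda_*\langle v\rangle^\gamma w\quad\text{if }\|f\|_q\le\eta_0 .$$

*Proof.* Use (2.1) and $\langle v^\sharp\rangle^2=\langle v\rangle^2+T_\theta^2|z|^2+2T_\theta|z|\,e\cdot v$.

Where $T_\theta|v_*|\le\langle v\rangle/4$, we have $\langle v^\sharp\rangle^2\ge\langle v\rangle^2/2$. Expand in the variable $\langle v\rangle^2$. The $e$-average of the bracket in (2.1) is then $O(\theta^2\langle v_*\rangle^2w)$ for $g=w$, and $O(\theta^2\langle v_*\rangle^2e^{-|v|^2/8})$ for $g=\mu$.

On the complementary region, the loss term is $O(\|f\|_q\langle v\rangle^\gamma g)$. There $w_*\le(4T_\theta)^qw$. The substitution $v_*\mapsto v^\sharp$ bounds the gain term by $C_q\|f\|_q\,w\,a_g$, and $a_g\lesssim\langle v\rangle^\gamma$. For $g\in C_c^2$, only this gain term remains at large $v$, and (2.2) handles bounded $v$. This proves (a).

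For $g=\mu$, all terms except that gain term are $o(\|f\|_q\langle v\rangle^\gamma w)$ as $v\to\infty$. Apply (2.6) to the collision taking $v^\sharp$ to $v$. Either $\langle v^\sharp\rangle\ge\langle v\rangle/12$, in which case $\mu(v^\sharp)=o(w(v^\sharp))$, or $w_*\le(\frac65S_\theta)^qw$. Hence
$$|Q(f,\mu)|\le\Big(\int b\,(\tfrac65S_\theta)^qS_\theta^{-3-\gamma}d\sigma+o(1)\Big)\|f\|_q\langle v\rangle^\gamma w .$$

For $Q(\mu,w)$ the complementary region is negligible, and $w(v^\sharp)/w(v)\to C_\theta^q$ for fixed $v_*,\theta$. Dominated convergence gives
$$Q(\mu,w)=\Big(-\int_{\theta\ge\theta_1}b\,(1-C_\theta^{q-3-\gamma})\,d\sigma+o(1)\Big)\langle v\rangle^\gamma w.$$
As $q\to\infty$, the first angular integral tends to zero and the second stays bounded below. Together with (a), this proves (b). ∎

We decrease $\eta_0$ so that $\|f\|_q\le\eta_0$ implies $\int(\mu+f)\,dv\ge\frac12$.

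**Lemma 7.2.** If $F_0\ge0$ and $\epsilon=\|F_0-\mu\|_q$ is small, there is a bounded solution on $[0,1]$ with $\|F-\mu\|_q\le C_0\epsilon$.

*Proof.* Take $\chi_2$ as in Section 6 and put $\bar w=w+K\mu(1-\chi_2)$. For large $K$, on $\Sigma_-$,
$$\mathcal R\bar w\le(1-\iota)(w+K\mu)+\iota\mu\,(C+K(1-c))\le\bar w .$$
Let $N(t)=\epsilon e^{C_1t}$, and suppose $G=\mu+g$ with $|g|\le N\bar w$. Split $g$ into parts bounded by $Nw$ and by $NK\mu$. Use Lemma 7.1, with exponent $q+2$ in (a) whenever the first argument has Gaussian decay. This gives
$$|Q(g,\mu)|+Q(G,N\bar w)\le N\big[(-\lambda_*+C\|g\|_q)\langle v\rangle^\gamma+C\big]w\le Y(N\bar w)$$
on $[0,1]$, if first $C_1$ is large and then $\epsilon$ is small. Thus $\mu\pm N\bar w$ are a supersolution and a subsolution of $YF=Q(G,F)$.

Let $Q_n$ have angular cutoff $\theta\ge1/n$. On successive intervals of length $1/n$, solve the linear problem
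$$YF_n=Q_n(G_n,F_n),\qquad G_n(t)=F_n(t-1/n),$$
with $G_n=\mu$ on the first interval. To do so, iterate the gain term and $\mathcal R$ along characteristics, starting from $\mu+N\bar w$. The iterates decrease and stay above both $0$ and $\mu-N\bar w$. Their limit is a solution with $F_n\ge0$ and $|F_n-\mu|\le N\bar w$.

Along a subsequence, $F_n\rightharpoonup F$ weak-$*$, and the traces converge likewise. Velocity averages converge strongly by the averaging lemma [20]. Therefore $G_n(v_*)F_n(v)\rightharpoonup F_*F$, and we can pass to the limit in the weak formulation.

It remains to prove $H^s$ regularity. By (2.3) with $\psi=1$, the integrals $\int G_{n*}(F_n'-F_n)^2\mathbf 1_{\theta\ge1/n}\,d\beta\,dx\,dt$ are bounded. Restrict to $\theta\ge\theta_1$ and use
$$(F_n'-F_n)^2\ge2(F_n'-F_n)(F'-F)-(F'-F)^2.$$
Let $n\to\infty$ and then $\theta_1\to0$. This bounds $\int F_*(F'-F)^2\,d\beta\,dx\,dt$, and (2.4) applies. ∎

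**Lemma 7.3.** Under the Maxwell law, $H=\iint\big(F\log(F/\mu)-F+\mu\big)$ is nonincreasing for every bounded solution. If $H$ is constant, then $F'F_*'=FF_*$, and $F/\mu$ is independent of $v$ on $\Sigma_+$.

*Proof.* Test with $\log(F+\delta)-\log\mu$. Let $\Pi(r)=\int_0^r\frac{y}{y+\delta}dy$. The angles $\theta\le\theta_1$ contribute at most
$$\int_{\theta\le\theta_1}F_*\big(\Pi(F')-\Pi(F)\big)d\beta=O(\theta_1^{2-2s}),$$
uniformly in $\delta$, by the substitution $v\mapsto v'$.

For the other angles, symmetrize in $v,v_*$ and use Fatou's lemma. As $\delta\to0$, their contribution has limit superior at most
$$\tfrac12\int_{\theta>\theta_1}\Big(FF_*\log\frac{F'F'_*}{FF_*}-F'F'_*+FF_*\Big)d\beta\le0.$$
The outward entropy flux is nonnegative by Jensen's inequality (the Darrozès–Guiraud inequality). Let $\theta_1\to0$. The equality cases give the last assertion, since $\iota>0$. ∎

**Global existence.** Let $F=\mu+f$ be a solution on $[0,T]$, with $T\ge1$, $\|f(0)\|_q\le\epsilon$ and $\sup_t\|f\|_q\le\eta_0$. We claim that $\sup_t\|f\|_q\le\eta$ when $\epsilon$ is small, independently of $T$. Take $\eta$ small enough for Lemma 7.2, with $C_0\eta\le\eta_0$. The claim then gives global existence by induction on unit intervals.

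We first record a comparison principle. Let $Q^+_{\theta_1}$ be the gain part of (2.1) over $\theta\ge\theta_1$. For a regular barrier $\bar f\ge0$, put $g=(f-\bar f)_+$. Suppose that $g=0$ initially, that $g(v)\le g(R_xv)$ on $\Sigma_-$, and that
$$Q(F,\bar f)+|Q(f,\mu)|-Q^+_{\theta_1}\big(F,(\bar f-f)_+\big)\le Y\bar f\quad\text{on }\{g>0\}. \tag{7.1}$$
Then $g=0$.

To see this, test $Yf=Q(F,f)+Q(f,\mu)$ with $W^2g$. Since $g\,(\bar f-f)_+=0$, the negative part of $f-\bar f$ contributes $-\int F_*(\bar f-f)_+W'^2g'\,d\beta$. Then (2.3), (2.5) and (7.1) give $\frac d{dt}\|Wg\|_{L^2}^2\le C\|Wg\|_{L^2}^2$. The principle also applies to $-f$, with $F$ unchanged.

Below, $o(1)$ refers to $\epsilon\to0$, uniformly in $T$.

*Step 1: velocity integrals are small.* Since $H(0)\lesssim\epsilon$, Lemma 7.3 and the Csiszár–Kullback inequality give $\|f(t)\|_{L^1}=o(1)$. By Proposition 3.3, for $t\ge\frac12$ we have $f=o(1)$ uniformly on compact subsets of $\Omega\times\mathbb R^3$. By Lemma 3.4(i), the same holds on each set $\{v\cdot n\ge\lambda,|v|\le1/\lambda\}$. Hence the outgoing flux of $f$ is $o(1)$. So is its incoming trace at bounded non-grazing velocities.

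Let $\zeta$ be a cutoff equal to $1$ on $\{t\ge1,\ v\cdot n\le-\lambda,\ |v|\le1/\lambda\}$ and supported in $\{t>\frac12,\ v\cdot n<-\lambda/2,\ |v|<2/\lambda\}$. Let $\sigma_0=o(1)$ bound the incoming trace of $|f|$ on $\operatorname{supp}\zeta$. Use the barrier
$$\bar f=\sigma_0+\eta_0(1-\zeta)+Kd(x).$$
Where $f>\bar f$, we have $\zeta>0$ and $Kd\le\eta_0$. There the left side of (7.1) is at most $C_\lambda$, while $Y\bar f\ge K\lambda/2-C_\lambda$. So for a suitable $K_\lambda$, we have $|f|\le o(1)+K_\lambda d$ where $\zeta=1$.

Combine these bounds and let $\lambda\to0$. We obtain
$$\sup_{t\ge1,\ x}\int|f|\,dv=o(1). \tag{7.2}$$

*Step 2: the pointwise bound.* On $[1,T]$, use $\bar f=Nw$ with $N=\max(\eta,\frac12\sup_t\|f\|_q)$. The initial condition for comparison holds by Lemma 7.2. The boundary condition holds because the flux of $f$ is $o(1)$.

For $|v|\ge R_0$, (7.1) follows from Lemma 7.1(b). For $|v|\le R_0$, its first two terms are at most $CN$. On the other hand, (7.2) and the substitution $v_*\mapsto v^\sharp$ give
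$$Q^+_{\theta_1}\big(F,(Nw-f)_+\big)\ge c\theta_1^{-2s}N-C_{\theta_1}a_{|f|}=c\theta_1^{-2s}N-o(1).$$
Choose $\theta_1$ small and then $\epsilon$ small. Then (7.1) holds, so $\sup_t\|f\|_q\le N$. This forces $\sup_t\|f\|_q\le\eta$ and proves the claim. Uniqueness follows from Theorem 1.

**Convergence.** As at the end of Section 6, any sequence of translates $F(t_n+\cdot)$ with $t_n\to\infty$ has a subsequence converging to a bounded solution $F_\infty$. Its entropy is constant. By Lemma 7.3, $F_\infty$ is a local Maxwellian, so $\log F_\infty=a_0+a_1\cdot v+a_2|v|^2$ and $YF_\infty=0$. Comparing powers of $v$ gives
$$\nabla a_2=0,\qquad\nabla^{\rm sym}a_1=-\partial_ta_2\,\mathrm{Id},\qquad\nabla a_0=-\partial_ta_1,\qquad\partial_ta_0=0 .$$
Thus $a_2$ is independent of $x$, and $a_1$ is affine in $x$. On $\partial\Omega$, Lemma 7.3 gives $a_2=-\frac12$ and $a_1=0$. Hence $a_1\equiv0$, and $F_\infty$ is a constant multiple of $\mu$. Conservation of mass identifies the constant. Dominated convergence gives convergence in $L^1$. ∎

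## 8. Proof of Theorem 3

For the Landau equation, let $\mathsf a(z)=|z|^{\gamma}(|z|^2\mathrm{Id}-z\otimes z)$ and $\mathsf A_f=\mathsf a*f$. Then
$$Q(f,g)=\operatorname{div}(\mathsf A_f\nabla g-g\operatorname{div}\mathsf A_f).$$
Take $s=1$ and $\mathcal E_F=|\nabla_vF|^2$, so that $\kappa\in[-1,2]$ and $\Xi$ is a Brownian motion. Sections 3–6 use the collision operator only through the following facts.

1. **Energy identities.** Identity (2.3) holds with dissipation $2\int\psi\,\mathsf A_f\nabla g\cdot\nabla g$ and with $\mathcal L_f=\mathsf A_f:\nabla^2+2\operatorname{div}\mathsf A_f\cdot\nabla$. The coefficient $c_ba_f$ becomes the bounded function $-\operatorname{div}\operatorname{div}\mathsf A_f$. Estimate (2.2) is immediate. Since $\gamma\le0$, we have $\mathcal L_MW^2\lesssim W^2$, which replaces (2.5).

2. **Coercivity and interior regularity.** Bounded solutions satisfy the standard bounds $\mathsf A_F\xi\cdot\xi\asymp\langle v\rangle^\gamma(|\xi|^2+|v\wedge\xi|^2)$. These give (2.4). After the linear change of variables of [22], they also make the equation uniformly elliptic on each sufficiently small velocity ball. Proposition 3.3 is then the Hölder estimate of [21].

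3. **Decomposition.** Define $Q_\varrho$ by the kernel $\phi_0(z/\varrho)\mathsf a(z)$, and put $Q^\bullet=0$. Lemma 2.1(b,c) follow from Cauchy–Schwarz and the smoothness of this kernel. Part (a) holds with last term $\varrho^{\gamma+1}\int_{\mathcal B}|g||\nabla\psi|$. After integration in $v_*$, this gives the summable factor $\varrho^{\gamma+4}$ wherever $\varrho^{\gamma+3}$ appeared.

With these substitutions, the proof of Theorem 1 applies unchanged. ∎

## References

1. R. Duan, S. Liu, S. Sakamoto, R. M. Strain, *Global mild solutions of the Landau and non-cutoff Boltzmann equations*, Comm. Pure Appl. Math. 74 (2021); arXiv:1904.12086.
2. Y. Guo, *Decay and continuity of the Boltzmann equation in bounded domains*, Arch. Ration. Mech. Anal. 197 (2010).
3. R. Alonso, Y. Morimoto, W. Sun, T. Yang, *De Giorgi argument for weighted $L^2\cap L^\infty$ solutions to the non-cutoff Boltzmann equation*, J. Stat. Phys. 190 (2023).
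4. L. Silvestre, S. Snelson, *Solutions to the non-cutoff Boltzmann equation uniformly near a Maxwellian*, Math. Eng. 5 (2023).
5. C. Henderson, S. Snelson, A. Tarfulea, *Classical solutions of the Boltzmann equation with irregular initial data*, arXiv:2207.03497.
6. D. Deng, S. Sakamoto, *Uniqueness and zeroth-order analysis of weak solutions to the non-cutoff Boltzmann equation*, arXiv:2602.15601.
7. K. Chen, Q.-H. Nguyen, T. Yang, *Scaling-critical theory for the Boltzmann and Landau equations*, arXiv:2509.14845.
8. D. Deng, *The non-cutoff Boltzmann equation in bounded domains*, arXiv:2308.00494.
9. Z. Ouyang, L. Silvestre, *Conditional $L^\infty$ estimates for the non-cutoff Boltzmann equation in a bounded domain*, arXiv:2305.02392.
10. Y. Guo, H. J. Hwang, J. W. Jang, Z. Ouyang, *The Landau equation with the specular reflection boundary condition*, Arch. Ration. Mech. Anal. 236 (2020), and its correction.
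11. K. Carrapatoso, S. Mischler, *The Landau equation in a domain*, preprint (2024).
12. Z. Ouyang, L. Wu, *Global well-posedness of Landau equation in bounded domains*, arXiv:2610.40517.
13. C. Kim, J. Seo, *Boundary-driven nonequilibrium for the Coulomb Landau equation*, arXiv:2610.30111.
14. W. Wang, *Weak–strong uniqueness for the Landau equation*, arXiv:2611.27178.
15. R. Alexandre, L. Desvillettes, C. Villani, B. Wennberg, *Entropy dissipation and long-range interactions*, Arch. Ration. Mech. Anal. 152 (2000).
16. R. Alexandre, Y. Morimoto, S. Ukai, C.-J. Xu, T. Yang, *Smoothing effect of weak solutions for the spatially homogeneous Boltzmann equation without angular cutoff*, Kyoto J. Math. 52 (2012).
17. P. Gressman, R. M. Strain, *Sharp anisotropic estimates for the Boltzmann collision operator and its entropy production*, Adv. Math. 227 (2011).
18. C. Imbert, L. Silvestre, *The weak Harnack inequality for the Boltzmann equation without cut-off*, J. Eur. Math. Soc. 22 (2020).
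19. C. Imbert, L. Silvestre, *Global regularity estimates for the Boltzmann equation without cut-off*, J. Amer. Math. Soc. 35 (2022).
20. R. DiPerna, P.-L. Lions, Y. Meyer, *$L^p$ regularity of velocity averages*, Ann. Inst. H. Poincaré C 8 (1991).
21. F. Golse, C. Imbert, C. Mouhot, A. Vasseur, *Harnack inequality for kinetic Fokker–Planck equations with rough coefficients and application to the Landau equation*, Ann. Sc. Norm. Super. Pisa 19 (2019).
22. S. Cameron, L. Silvestre, S. Snelson, *Global a priori estimates for the inhomogeneous Landau equation with moderately soft potentials*, Ann. Inst. H. Poincaré C 35 (2018).
23. Y. Guo, *Bounded solutions for the Boltzmann equation*, Quart. Appl. Math. 68 (2010).
24. L. Silvestre, *A new regularization mechanism for the Boltzmann equation without cut-off*, Comm. Math. Phys. 348 (2016).
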